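# Schauder bases in preduals and C\*-algebras beyond hyperfiniteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Potapov and Sukochev constructed Schauder bases in the preduals and $L^p$-spaces of the hyperfinite factors of types $\mathrm{II}_1$, $\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$, $0<\lambda\le1$. We replace hyperfiniteness by Kirchberg's QWEP, and within that class we obtain necessary and sufficient conditions. A separable QWEP C\*-algebra, or a separable predual of a QWEP von Neumann algebra, has a basis if and only if it has the bounded approximation property. For QWEP factors of every type and for every faithful normal state, we characterize when one orthonormal system is a basis of a given dense C\*-subalgebra and of all the $L^p$-spaces. In particular, $C_r^*(\mathbb F_n)$ and the predual of the free group factor have a common orthonormal Schauder basis.

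## 1. Introduction

Let $\varphi$ be a faithful normal state on a von Neumann algebra $M$. As in [PS], put
$$\langle x,y\rangle=\varphi(y^*x),\qquad \|x\|_1=\sup_{\|y\|\le1}|\langle x,y\rangle| .$$
The completion $L^1(M,\varphi)$ is the predual $M_*$, and $L^p(M,\varphi)=[M,L^1(M,\varphi)]_{1/p}$ (see [Ko]). "Basis" means Schauder basis, and BAP means bounded approximation property.

### Previous results

* Potapov and Sukochev [PS] constructed Haar systems in the hyperfinite factors of types $\mathrm{II}_1$, $\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$, $0<\lambda\le 1$, with product states. These systems are bases of all $L^p$, $1\le p<\infty$, and in the semifinite case of all separable symmetric spaces. For $0<\lambda<1$, their estimate of the basis constant is no better than $3+4/\lambda$. Walsh bases for $1<p<\infty$ appear in [CPS].
* Junge, Nielsen, Ruan and Xu [JNRX] proved that $L^p(M)$ has a completely bounded basis for each $1\le p<\infty$ and each hyperfinite $M$ with separable predual. They proved the same for separable nuclear C\*-algebras.
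* For $1<p<\infty$, [JNRX] and Junge–Ruan [JR] give completely bounded bases beyond the hyperfinite case. These exist in $L^p(L\Gamma)$ when $L\Gamma$ is QWEP and the countable group $\Gamma$ has the approximation property, for example when $\Gamma$ is free. These results treat one exponent at a time and exclude both endpoints.
* The algebra $C_r^*(\mathbb F_n)$ has the metric approximation property [H1], but the Fourier partial sums over balls are unbounded on $L^p$ for $p>3$ and $p<3/2$ [BF]. For recent work on Fourier summation on free groups, see [G+] and [MV].
* Pisier [Pi] combined QWEP with approximation properties to factor through matrix algebras by maps that need not be uniformly completely bounded. He deduced that $L\mathbb F_n\cong B(\ell_2)$ as Banach spaces.

### New results

For general separable Banach spaces, BAP does not imply the existence of a basis [Sz]. For QWEP algebras it does.

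**Theorem A.** *Let $X$ be a separable infinite-dimensional Banach space which is either a QWEP C\*-algebra or the predual of a QWEP von Neumann algebra. Then $X$ has a basis if and only if it has BAP.*

The second theorem keeps the main additional feature of [PS]: one orthonormal system works for all exponents.

**Theorem B.** *Let $M$ be a QWEP von Neumann algebra with separable predual which is either an infinite-dimensional factor or an algebra of type II. Let $\varphi$ be any faithful normal state, and let $A\subset M$ be a separable weak\*-dense C\*-subalgebra. The following are equivalent.*

1. *There are finite-rank maps $T_n:A\to A$, uniformly bounded for both $\|\cdot\|$ and $\|\cdot\|_1$, with $\|T_nx-x\|\to0$ for all $x\in A$.*
2. *$A$ has a $\varphi$-orthonormal Schauder basis.*
3. *Every norm-dense subspace $D\subset A$ contains a $\varphi$-orthonormal sequence which is a basis of $A$ and of every $L^p(M,\varphi)$, $1\le p<\infty$, with basis constant bounded independently of $p$.*

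*If $\varphi$ is a trace, the sequence in (3) is also a basis of $\mathfrak E(M,\varphi)$ for every separable symmetric function space $\mathfrak E$ on $(0,1)$.*

**Corollary.** *Let $\Gamma$ be a countable, nonamenable, weakly amenable, hyperlinear group. Then $\ell_2(\Gamma)$ has an orthonormal basis of finitely supported functions which is a Schauder basis of $C^*_r(\Gamma)$, of the Fourier algebra $A(\Gamma)=L^1(L\Gamma)$, and of every separable symmetric space over $L\Gamma$.*

The corollary applies to $\mathbb F_n$ for $2\le n\le\infty$, and to all nonelementary residually finite hyperbolic groups [Oz2]. To my knowledge, even the existence of a basis in $C_r^*(\mathbb F_2)$ or in $A(\mathbb F_2)$ is new.

In the hyperfinite case, we obtain a universal constant and include the type omitted in [PS].

**Theorem C.** *Every infinite-dimensional hyperfinite factor $M$ with separable predual, including those of type $\mathrm{III}_0$, has a faithful normal state and an orthonormal Haar system which is a basis of every $L^p$, $1\le p<\infty$, with basis constant at most $2$. Its partial sum operators on $M$ have cb-norm at most $2$.*

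The bases in Theorems A and B are not explicit, and I do not claim that they are completely bounded. I treat symmetric spaces only for finite traces.

The enlargement and absorption arguments below descend from Johnson–Rosenthal–Zippin [JRZ] and Pełczyński [Pe]. The space of convergent sequences in Section 3 follows an idea of Lusky [Lu], and the infinite products of projections follow Johnson [Jo]. The use of QWEP is modelled on [Pi].

## 2. Standard facts

**(F1) Local reflexivity.** If $F$ is finite-dimensional, every linear map $\theta:F\to X^{**}$ is a pointwise weak\* limit of maps $F\to X$ of norm at most $\|\theta\|$.

**(F2) Lifting.** Let $\rho:B\to C$ be a surjective \*-homomorphism and let $F\subset C$ be finite-dimensional. Then there is a linear $\theta:F\to B$ with $\rho\theta=\mathrm{id}$ and $\|\theta\|\le2$. Indeed, $\|b(1-e_\alpha)\|\to\|\rho(b)\|$ for an approximate unit $(e_\alpha)$ of $\ker\rho$, so it suffices to multiply any linear lifting by $1-e_\alpha$.

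**(F3) QWEP** ([Ki], [Oz1]). A C\*-algebra $C$ is QWEP if there is a surjective \*-homomorphism $\rho:B\to C$, where $B\subset B(H)$ and the inclusion $B\to B^{**}$ extends to a completely positive contraction on $B(H)$. Then $\rho$ extends to a completely positive contraction $v:B(H)\to C^{**}$. If $C$ is a von Neumann algebra, $v$ can also be taken with values in $C$. By the multiplicative domain property,
$$v(xb)=v(x)\rho(b)\qquad(x\in B(H),\ b\in B).$$

Nuclear C\*-algebras and hyperfinite von Neumann algebras are QWEP. The property passes to corners and to ranges of conditional expectations. A tracial von Neumann algebra with separable predual is QWEP if and only if it embeds, preserving the trace, into a tracial ultraproduct of matrix algebras. Any free ultrafilter on $\mathbb N$ may be used.

We use modular theory as in [Ta]. The structure theorems for type III factors are stated where they are needed.

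## 3. Proof of Theorem A

Only sufficiency needs proof. Assume that $X$ has BAP with constant $\Lambda$. We speak of the *C\*-case*, $X=A$, and the *predual case*, $X=M_*$.

If the algebra is subhomogeneous, then $A^{**}$, respectively $M$, is a finite direct sum of matrix algebras over abelian algebras. Thus $X$ is an $\mathcal L_\infty$-space, respectively an $\mathcal L_1$-space, and has a basis by [JRZ]. Assume from now on that the algebra is not subhomogeneous.

A *model* is a finite-dimensional C\*-algebra in the C\*-case, and the predual of one in the predual case. Direct sums in this section are $c_0$-sums and $\ell_1$-sums, respectively. The lexicographically ordered matrix units form a basis of each model with constant at most $2$.

Let $Z=\bigoplus_nZ_n$, where $(Z_n)$ lists every model infinitely often. Adding countably many models to $Z$ does not change its isometry class.

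### Step 1. $X\cong X\oplus Z$

Since $Z\cong Z\oplus Z$, it suffices to find a complemented copy of $Z$ in $X$. Note that every finite-dimensional C\*-algebra is a $1$-complemented subalgebra of $\mathbb M_j$ for all large $j$.

*Predual case.* The type decomposition gives orthogonal projections $p_j\in M$ and unital copies $\mathbb M_j\subset p_jMp_j$. Compressions followed by slice maps give a normal contractive projection onto $\prod_j\mathbb M_j$. Now pass to preduals.

*C\*-case.* We first find mutually orthogonal hereditary subalgebras $A_j$, each with an irreducible representation of dimension at least $j$.

Let $B\subset A$ be hereditary and not subhomogeneous. By Kadison transitivity there is a self-adjoint $c\in B$ which, in some irreducible representation, has both $1$ and $-1$ as eigenvalues of multiplicity at least $j$. Put $f_\pm(t)=\max(\pm t-\frac12,0)$. Choose continuous $g_\pm\ge0$ with $g_++g_-=1$ and $g_\pm f_\mp=0$.

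In any irreducible representation $\pi$ of $B$, the algebra $B_\pm=\overline{g_\pm(c)Bg_\pm(c)}$ acts irreducibly on the closed range of $g_\pm(\pi(c))$, if that range is nonzero. The two ranges span the representation space. So one of the two algebras, say $B_+$, is not subhomogeneous. Take $A_j=\overline{f_-(c)Bf_-(c)}$ and continue inside $B_+$.

Let $G\subset\mathbb M_j$ be a model. Extend the irreducible representation of $A_j$ to $A$, compress to a $j$-dimensional subspace of the original representation space, and project onto $G$. This gives a contraction $R_j:A\to G$ that vanishes on $A_i$ for $i\ne j$. Its second adjoint has a contractive right inverse with values in $A_j^{**}$. By (F1) and a small perturbation, $R_j$ has a right inverse $I_j:G\to A_j$ of norm at most $2$.

Assign disjoint infinite sets of large indices $j$ to the models $Z_n$, and let $(x_m)$ be dense in $A$. By compactness, the set assigned to $Z_n$ contains indices $j(n)\ne j'(n)$ with
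$$\|(R_{j(n)}-R_{j'(n)})x_m\|\le 1/n\qquad(m\le n).$$
Then $x\mapsto((R_{j(n)}-R_{j'(n)})x)_n$ maps $A$ boundedly into $Z$. It is a left inverse of the bounded map $(z_n)\mapsto\sum_n I_{j(n)}z_n$.

### Step 2. Factorization through models

**Lemma 3.1.** *For every finite-dimensional $E\subset X$ there are a model $G$ and maps $a:X\to G$, $b:G\to X$ with*
$$\|a\|\le3\Lambda^2,\qquad\|b\|\le1,\qquad ba|_E=\mathrm{id}.$$
*In the predual case, given a finite-dimensional $F\subset M$ and $\varepsilon>0$, we can also arrange that $\|(ba)^*|_F\|\le1+\varepsilon$.*

*Proof.* Let $\mathcal S$ be the set of operators $ba$ that factor through a model with $\|a\|\|b\|\le2\Lambda^2$. Let $T_0$ be a finite-rank operator on $X$ of norm at most $\Lambda$. Put $(C,T)=(A,T_0)$ in the C\*-case and $(C,T)=(M,T_0^*)$ in the predual case.

Take $v:B(H)\to C^{**}$ from (F3), and a lifting $\theta:T(C)\to B$ from (F2). Then $w=T^{**}v:B(H)\to T(C)$ has norm at most $\Lambda$, and $w\theta T=T^2$.

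Apply (F1) to $w^*$, and use the density of the finite-rank operators in $B(H)_*$. This shows that $w$ is a pointwise limit of maps $w':B(H)\to T(C)$ of norm at most $\Lambda$, each satisfying $w'=w'(p\,\cdot\,p)$ for some finite-rank projection $p$. Hence $T^2$ is a norm limit of compositions
$$C\xrightarrow{\ p\theta(T\,\cdot)p\ }pB(H)p\xrightarrow{\ w'\ }C.$$
In the predual case both maps are normal. So $T_0^2$ lies in the norm closure of $\mathcal S$. Consequently some net $(S_\alpha)\subset\mathcal S$ tends strongly to the identity.

In the predual case we modify this net. The set $\mathcal S$ is convex, because direct sums of models are models. Fix a faithful normal state $\varphi$ and a basis $(f_i)$ of $F$. Since $S_\alpha^*f_i\to f_i$ weakly in $L^2(M,\varphi)$, Mazur's theorem allows us to assume that
$$\varphi(d_\alpha)\to0,\qquad\text{where } d_\alpha=\sum_i|S_\alpha^*f_i-f_i|^2 .$$
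For fixed $\delta>0$, the projections $e_\alpha=1_{[0,\delta^2]}(d_\alpha)$ tend strongly to $1$. Let $R_\alpha$ be the preadjoint of right multiplication by $e_\alpha$. Then $S_\alpha R_\alpha$ belongs to $\mathcal S$ and tends strongly to the identity. Moreover,
$$\|(S_\alpha R_\alpha)^*f_i-f_ie_\alpha\|=\|(S_\alpha^*f_i-f_i)e_\alpha\|\le\delta .$$
For small $\delta$, this gives $\|(S_\alpha R_\alpha)^*|_F\|\le1+\varepsilon/2$.

In both cases, composing on the left with an operator close to the identity makes the approximation exact on $E$. Finally rescale $a$ and $b$. ∎

### Step 3. Projections onto models

Put $Y=X\oplus Z$. Given $E$ and $m$, take $G,a,b$ from Lemma 3.1, and choose $l>m$ with $Z_l=G$. Define
$$P(x;z)=(by;\ z_1,\dots,z_m,0,\dots,0,\ y-aby,\ 0,\dots),\qquad y=ax+z_l,$$
where $y-aby$ is in position $l$.

The map $(y,z_1,\dots,z_m)\mapsto(by;z_1,\dots,z_m,0,\dots,y-aby,0,\dots)$ has left inverse $(x;z)\mapsto(ax+z_l,z_1,\dots,z_m)$. So $P$ is a projection whose range is isomorphic to a model, and all constants depend only on $\Lambda$. The range contains $E\oplus Z_1\oplus\dots\oplus Z_m$ and is contained in $b(G)\oplus Z_1\oplus\dots\oplus Z_l$.

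Iterate, each time taking the new $m$ to be the previous $l$, and the new $E$ to contain $b(G)$ and the next term of a dense sequence. We obtain uniformly bounded projections $P_n$. Their ranges $Y_n$ increase, have dense union, and are uniformly isomorphic to models. In particular,
$$Y\oplus\bigoplus_nY_n\cong Y\cong X. \tag{3.1}$$

It remains to give the left side of (3.1) a finite-dimensional decomposition whose blocks are uniformly isomorphic to the $Y_n$. Concatenating the bases of the blocks then gives a basis.

### Step 4. The decomposition

*C\*-case.* Let $\mathcal C$ be the space of convergent sequences $(y_n)$ with $y_n\in Y_n$, under the supremum norm. The limit map $\mathcal C\to Y$ has kernel $\bigoplus Y_n$ and bounded right inverse $y\mapsto(P_ny)$. Thus $\mathcal C\cong X$ by (3.1).

The maps
$$(y_k)_k\mapsto(y_1,\dots,y_n,y_n,y_n,\dots)$$
are commuting contractive projections that tend strongly to the identity. Their $n$-th difference has range $\{(0,\dots,0,y,y,\dots):y\in Y_n\}$, which is isometric to $Y_n$.

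*Predual case.* Suppose that $(f;\zeta)\in Y^*$ and that $\zeta$ is supported on the first $m$ coordinates. Then $P^*(f;\zeta)$ has components $(ba)^*f$, $\zeta$, and $b^*f$ in position $l$. The norm on $Y^*$ is a supremum norm, and $\|b\|\le1$.

The range of $P_n^*$ is finite-dimensional and supported on the coordinates already used. So the last assertion of Lemma 3.1 lets us choose $P_{n+1}$ with
$$\|P_{n+1}^*|_{P_n^*Y^*}\|\le1+2^{-n}.$$
Hence the products $P_nP_{n+1}\cdots P_k$ are uniformly bounded. On each $Y_j$ they are eventually constant in $k$, so they converge strongly to uniformly bounded projections $Q_n$ onto $Y_n$. These satisfy $Q_nQ_k=Q_{\min(n,k)}$.

Put $Q_0=0$ and $Y_0=0$. The spaces $W_n=(Q_n-Q_{n-1})Y$ form a finite-dimensional decomposition of $Y$. Therefore $Y\oplus\bigoplus_n Y_{n-1}$ has a finite-dimensional decomposition with blocks $W_n\oplus Y_{n-1}$, which are uniformly isomorphic to $Y_n$. This proves Theorem A. ∎

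## 4. Embeddings and Haar systems

In Sections 4–6, algebras carry faithful normal positive functionals, not necessarily normalized. The inner product and $\|\cdot\|_1$ are defined as in the introduction, and $\|\cdot\|_2$ is the Hilbert norm.

For a linear map $T$ between subspaces of such algebras, let $|T|$ be the larger of its operator norms for $\|\cdot\|$ and for $\|\cdot\|_1$. A **$K$-embedding** is a linear map $\theta$ that preserves inner products and satisfies $|\theta|\le K$.

Suppose that $T:M\to N$ has an adjoint $T^\dagger:N\to M$ for the inner products. The two norms are dual to each other, so
$$|T|=|T^\dagger|=\max(\|T\|,\|T^\dagger\|). \tag{4.1}$$
By interpolation, $|T|$ bounds the norm of $T$ on every $L^p$.

A unital von Neumann subalgebra is **invariant** if the modular group preserves it. By Takesaki's theorem, the orthogonal projection onto it is then a conditional expectation. In particular, the inclusion is a $1$-embedding.

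**Lemma 4.1.** *Let $F$ be finite-dimensional, and let $\theta_\alpha$ be maps from $F$ into possibly varying algebras. Suppose that $\limsup|\theta_\alpha|\le K$ and that $\langle\theta_\alpha x,\theta_\alpha y\rangle\to\langle x,y\rangle$ on $F$. Then $F$ has a $(K+1)$-embedding onto some $\theta_\alpha(F)$.*

*Proof.* The Gram operators $G_\alpha$ of $\theta_\alpha$ tend to $\mathrm{id}_F$. Use $\theta_\alpha G_\alpha^{-1/2}$. ∎

**Lemma 4.2.** *If $c^{-1}\varphi\le\psi\le c\varphi$, there is a $\sqrt c$-embedding of $(M,\psi)$ onto $(M,\varphi)$.*

*Proof.* Work in the standard form, with conjugation $\mathcal J$. The map $x\xi_\varphi\mapsto x\xi_\psi$ defines an invertible $a'\in M'$ with $\|(a')^{\pm1}\|\le\sqrt c$. Then $a=\mathcal Ja'\mathcal J\in M$ satisfies $a\xi_\varphi=\xi_\psi$. So $x\mapsto xa$ preserves inner products, and its adjoint is $x\mapsto xa^{-1}$. ∎

A **tower** is an increasing sequence $\mathbb C=N_0\subset N_1\subset\cdots$ of finite-dimensional C\*-algebras, with a common unit and compatible faithful positive functionals, such that each $N_k$ is invariant in $N_{k+1}$.

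**Proposition 4.3.** *Every tower has an orthonormal system $(\eta_m)$ such that each $N_k$ is spanned by an initial segment. The orthogonal projections $H_m$ onto $\operatorname{span}\{\eta_1,\dots,\eta_m\}$ satisfy $\|H_m\|_{cb}\le2$ and $|H_m|\le2$. These bounds hold on any algebra in which some $N_k$ containing $\eta_1,\dots,\eta_m$ is invariant.*

*Proof.* We first refine an inclusion $N_k\subset N_{k+1}=N$. Write the modular group as $\operatorname{Ad}h^{it}$ on $N$ and as $\operatorname{Ad}d^{it}$ on $N_k$, with $d\in N_k$ positive and invertible. Then $h$ commutes with $d$, and $g=d^{-1}h$ lies in $N_k'\cap N$.

Choose a maximal abelian subalgebra $C$ of $N_k'\cap N$ containing $g$. It contains the centres of $N_k$ and $N$, and the modular group fixes it pointwise. For an atom $p$ of $C$, the algebra $N_kp$ has trivial relative commutant in the matrix algebra $pNp$, so $N_kp=pNp$. Hence $N_k\vee C=C'\cap N$.

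First pass through the algebras $N_k\vee C_1$, where $C_1$ grows from the centre of $N_k$ to $C$ by splitting one atom in two at each step. Then pass through the algebras $C_1'\cap N$, where $C_1$ shrinks from $C$ to the centre of $N$ by merging two atoms at each step. All these algebras are invariant. Up to unchanged summands, each step $B\subset\tilde B$ has one of the forms
$$\mathbb M_a\subset\mathbb M_a\oplus\mathbb M_a,\qquad \mathbb M_a\oplus\mathbb M_b\subset\mathbb M_{a+b}.$$

Choose minimal projections $e_1,\dots,e_s$ of $B$ that sum to $1$ and are fixed by the modular group. Then $\tilde B\ominus B$ is the orthogonal sum of the spaces $e_i(\tilde B\ominus B)e_j$, each of dimension at most one. Take a unit vector from each nonzero space, in lexicographic order.

Let $\mathcal E,\tilde{\mathcal E}$ be the expectations onto $B,\tilde B$. Every intermediate projection has the form
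$$Hx=e\,\tilde{\mathcal E}(x)+e'\big[\tilde{\mathcal E}(x)f+\mathcal E(x)(1-f)\big]+(1-e-e')\,\mathcal E(x),$$
where $e=\sum_{i<i_0}e_i$, $e'=e_{i_0}$ and $f=\sum_{j\le j_0}e_j$. The three terms have orthogonal left supports, and the bracket has norm at most $\sqrt2\|x\|$. Thus $\|Hx\|^2\le(1+2+1)\|x\|^2$, and the same holds at every matrix level. Since $H^\dagger=H$, (4.1) gives $|H|\le2$. ∎

We call $(\eta_m)$ the **Haar system** of the tower.

## 5. A tower with the same local structure as $M$

**Proposition 5.1.** *Let $(M,\varphi)$ be as in Theorem B. There are a tower $(N_k)$ and a constant $K$ such that:*

* **(T1)** *every $N_k$ has a $K$-embedding in $M$;*
* **(T2)** *every finite-dimensional subspace of $M$ has a $K$-embedding in some $N_k$.*

QWEP enters through the next two lemmas.

**Lemma 5.2.** *Let $L=\bigoplus_{i=1}^s\mathbb M_{k_i}\otimes P_i$ carry the functional $\bigoplus\psi_i\otimes\tau_i$. Assume that each $P_i$ is QWEP with separable predual and that $\tau_i$ is a tracial state. Then every finite-dimensional $F\subset L$ has a $3$-embedding in $\bigoplus(\mathbb M_{k_i}\otimes\mathbb M_{m_i},\psi_i\otimes\mathrm{tr})$ for suitable $m_i$.*

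*Proof.* Write the functional as $\tau(d\,\cdot)$, where $\tau=s^{-1}\bigoplus\mathrm{tr}\otimes\tau_i$ and $d\in\bigoplus\mathbb M_{k_i}\otimes1$. By (F3), $(L,\tau)$ embeds in a tracial ultraproduct of algebras $L_\nu=\bigoplus\mathbb M_{k_i}\otimes\mathbb M_{m_i(\nu)}$, in such a way that $d$ is represented by a constant sequence.

By (F2), lift $F$ to $\prod_\nu L_\nu$ by a map $(\theta_\nu)$ of norm at most $2$. The quantities $\langle x,y\rangle=\tau(dy^*x)$ and $\|x\|_1=\tau(|xd|)$ are the ultralimits of the corresponding quantities for $\theta_\nu x$ and $\theta_\nu y$. The convergence is uniform on the unit sphere of $F$. Apply Lemma 4.1. ∎

**Lemma 5.3.** *Let $M$ be QWEP and let $\varphi$ be a faithful normal state. Every finite-dimensional $F\subset M$ has a $3$-embedding in a matrix algebra with a faithful state.*

*Proof.* Take $v:B(H)\to M$ from (F3) and $\theta:F\to B$ from (F2). Let $\omega$ be the state $\varphi\circ v$, and write $b\chi=\chi(\cdot\,b)$ for a functional $\chi$ on $B(H)$. Then
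$$\omega(\theta(y)^*\theta(x))=\langle x,y\rangle,\qquad\|\theta(x)\omega\|\le\|x\|_1\qquad(x,y\in F).$$

Let $(x_j)$ be a finite $\frac12$-net in the unit sphere of $(F,\|\cdot\|_1)$. Renorm $B(H)_*$ by
$$\max\Big(\|\chi\|,\ \max_j\|\theta(x_j)\chi\|\Big).$$
The bidual norm on $B(H)^*$ is given by the same formula, as one sees by taking the second adjoint of the isometry $\chi\mapsto(\chi,(\theta(x_j)\chi)_j)$.

By Goldstine's theorem, $\omega$ is a weak\* limit of normal functionals $\chi_\alpha$ in the new unit ball. Since $\|\chi_\alpha\|\le1$ and $\chi_\alpha(1)\to1$, the distance from $\chi_\alpha$ to its absolute value tends to $0$. So there are finite-rank states $\psi_\alpha$ with $\|\psi_\alpha-\chi_\alpha\|\to0$.

Let $s_\alpha$ be the support of $\psi_\alpha$. Choose a finite-rank projection $p_\alpha\ge s_\alpha$ with $p_\alpha\theta(x)s_\alpha=\theta(x)s_\alpha$ for all $x\in F$. Consider the maps $\theta_\alpha=p_\alpha\theta(\cdot)p_\alpha$ into $(p_\alpha B(H)p_\alpha,\psi_\alpha)$. They preserve inner products asymptotically, and the choice of the net $(x_j)$ gives $\limsup|\theta_\alpha|\le2$. Perturb $\psi_\alpha$ slightly to make it faithful on $p_\alpha B(H)p_\alpha$, and apply Lemma 4.1. ∎

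### Proof of Proposition 5.1

Fix finite-dimensional subspaces $F_1,F_2,\dots$ of $M$ such that every finite-dimensional subspace of $M$ has a $2$-embedding in some $F_n$. This is possible because an orthonormal basis of a $d$-dimensional subspace determines a pair of norms on $\mathbb C^d$, and such pairs form a separable metric space.

**Case 1: $M$ is a factor of type $\mathrm I_\infty$.** Choose finite-rank projections $p_k\uparrow1$ that commute with the density of $\varphi$. Put $N_k=p_kMp_k\oplus\mathbb C(1-p_k)$. Then (T1) is clear, and (T2) follows from Lemma 4.1 applied to the conditional expectations.

**Case 2: $M$ is a factor of type $\mathrm{III}_\lambda$, $0<\lambda\le1$.** By Lemma 5.3, $F_n$ has a $3$-embedding in some $(\mathbb M_{k_n},\psi_n)$. The tower $N_k=\bigotimes_{n\le k}(\mathbb M_{k_n},\psi_n)$ satisfies (T2).

Since $M\cong N_k\otimes M$, the algebra $N_k$ is an invariant subalgebra of $(M,\varphi')$ for some faithful normal state $\varphi'$. For (T1) it remains to pass from $\varphi'$ to $\varphi$.

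Suppose that $\lambda=1$. The Connes–Størmer theorem [CS] gives unitaries $u_j$ with $\|\varphi\circ\operatorname{Ad}u_j-\varphi'\|\to0$. Apply Lemma 4.1 to $\operatorname{Ad}u_j|_{N_k}$.

Suppose that $\lambda<1$, and put $t_0=2\pi/|\log\lambda|$. We use two results of Connes on a faithful normal positive functional $\chi$ on a $\mathrm{III}_\lambda$ factor [Co1, §§3.4, 4.2]. First, $\sigma^\chi_{t_0}$ is inner. Second, if $\sigma_{t_0}^\chi=\mathrm{id}$, then the centralizer of $\chi$ is a factor.

Apply them to $\chi(x)=\varphi(x_{11})+\lambda\varphi'(x_{22})$ on $\mathbb M_2(M)$. A unitary implementing $\sigma_{t_0}^\chi$ lies in the centre of the centralizer. Write it as $g^{-it_0}$, with $g$ in that centre and $\lambda\le g\le1$. Then $\chi_0=\chi(g\,\cdot)$ has $\sigma_{t_0}^{\chi_0}=\mathrm{id}$. Its centralizer is therefore a finite factor, with trace $\chi_0$, and contains $e_{11}$ and $e_{22}$.

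Since $\chi_0(e_{22})\le\lambda\le\chi_0(e_{11})$, the centralizer contains a partial isometry $w$ with $w^*w=e_{22}$ and $ww^*\le e_{11}$. The map $x\mapsto wxw^*$ between the two corners has adjoint $y\mapsto w^*yw$, and so is a $1$-embedding. Applying Lemma 4.2 in both corners gives a $\lambda^{-3/2}$-embedding of $(M,\varphi')$ in $(M,\varphi)$.

**Case 3: $M$ is of type II, or is a factor of type $\mathrm{III}_0$.** We first show that $M$ has an increasing sequence $(M_k)$ of invariant type II subalgebras with weak\*-dense union. In type II, take $M_k=M$.

In type $\mathrm{III}_0$, use Connes' discrete decomposition $M=Q\rtimes\mathbb Z$ ([Co1, §5.3], [Ta, §XII.3]). Here $Q$ is of type $\mathrm{II}_\infty$, and $\mathbb Z$ acts ergodically on its diffuse centre. The algebra $Q$ is the centralizer of a lacunary weight $\hat\tau$, dual to a trace on $Q$. By the Connes–Takesaki comparison theorem ([CT], [Ta, §XII.4]),
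$$(M,\varphi)\cong(eMe,\hat\tau(h\,\cdot))$$
for some $h\in Q_+$ with support $e$.

Let $U$ be the unitary implementing the action. Choose nonzero central projections $z_k\downarrow0$ in $Q$, and let $Q_k$ be generated by $Q$ and $U(1-z_k)$. These algebras increase and have dense union. By recurrence, $z_k$ has full central support in $Q_k$. Also $z_kQ_kz_k=Qz_k$, so $Q_k$ is of type II. The group $\sigma^{\hat\tau}$ fixes $Q$ and multiplies $U$ by central unitaries of $Q$, so it preserves $Q_k$. Hence $M_k=eQ_ke$ is preserved by $\sigma_t^\varphi=\operatorname{Ad}h^{it}\circ\sigma_t^{\hat\tau}$.

Now start from $\omega_0=\varphi$ and $N_0=\mathbb C$. We construct faithful normal positive functionals $\omega_n$ and increasing finite-dimensional subalgebras $N_n$ with the following properties.

* (a) $\omega_{n-1}\le\omega_n\le(1+2^{-n})\omega_{n-1}$, and the two modular groups agree on $N_{n-1}$.
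* (b) For all large $k$ we have $N_n\subset M_k$, and both algebras are invariant for $\omega_n$.
* (c) The subspace $F_n\subset(M,\varphi)$ has a $48$-embedding in $(N_n,\omega_n)$.

Note that (a) implies $\varphi\le\omega_n\le4\varphi$. Assume that stage $n-1$ is complete, and write $N=N_{n-1}$.

*Passing to a type II algebra.* By Lemma 4.2, $F_n$ has a $2$-embedding in $(M,\omega_{n-1})$. Apply Lemma 4.1 to the expectations onto the $M_k$. This gives a $4$-embedding of $F_n$ in $(L,\omega_{n-1})$, where $L=M_k\supset N$ for some large $k$.

*Making the density discrete.* Write $\omega_{n-1}|_L=\mathrm{Tr}(h\,\cdot)$ for a faithful normal semifinite trace $\mathrm{Tr}$ on $L$. Write the modular group on $N$ as $\operatorname{Ad}d^{it}$, with $d\in N$ positive and invertible. As in Proposition 4.3, $h=dg$, where $g$ is positive, nonsingular, and affiliated with $N'\cap L$.

Choose a Borel function $g'$ of $g$, taking countably many values, with $g\le g'\le(1+2^{-n})g$. The bounded operator $b=g'g^{-1}$ lies in $N'\cap L$ and in the centralizer of $\omega_{n-1}$. Put $\omega_n=\omega_{n-1}(b\,\cdot)$. Then (a) holds, the $M_j$ with $j\ge k$ remain invariant, and $\omega_n|_L=\mathrm{Tr}(dg'\,\cdot)$. By Lemma 4.2, $F_n$ has an $8$-embedding in $(L,\omega_n)$.

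*Splitting off matrix algebras.* Let $r$ be a finite sum of eigenprojections of $g'$ with $\omega_n(1-r)$ small. Then $\mathrm{Tr}(r)<\infty$, so $rLr$ is of type $\mathrm{II}_1$. Denote its centre-valued trace by $\mathrm{ctr}$. The algebra $B$ generated by $Nr$ and $g'r$ is finite-dimensional. Let $(e^a_{uv})$ be matrix units for $B$.

Given an integer $m$, partition $r$ into finitely many central projections $z_i$ of $rLr$ on which each $\lfloor m\,\mathrm{ctr}(e_{11}^a)\rfloor$ has a constant value $n_{ai}$. Under $e_{11}^az_i$, choose $n_{ai}$ orthogonal projections $p$ with $\mathrm{ctr}(p)=z_i/m$. Let $q$ be the sum of all the projections $e_{u1}^ape_{1u}^a$. Then $q$ commutes with $B$, and $\mathrm{ctr}(r-q)\le(\dim B)/m$.

For fixed $i$ the chosen projections $p$ are equivalent, so we can join them by matrix units $w_{pp'}$. The elements $e_{u1}^aw_{pp'}e_{1u'}^{a'}$ are then matrix units with unit $qz_i$, and their span contains $Bqz_i$. Discarding zero summands, we obtain
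$$qLq=\bigoplus_i\mathbb M_{k_i}\otimes P_i,\qquad Bq\subset\bigoplus_i\mathbb M_{k_i}\otimes1,$$
where each $P_i$ is QWEP and of type $\mathrm{II}_1$. Since $dg'q\in Bq$, the restriction of $\omega_n$ to $qLq$ has the form required in Lemma 5.2.

*Defining $N_n$.* The projection $q$ lies in the centralizer of $\omega_n$. So the compression $x\mapsto qxq$ is adjoint to the inclusion of $qLq$, and is contractive for both norms. By choosing first $r$ and then $m$ large, we make $\omega_n(1-q)$ arbitrarily small. Lemma 4.1 then gives a $16$-embedding of $F_n$ in $qLq$. Lemma 5.2 turns it into a $48$-embedding in some $\bigoplus\mathbb M_{k_i}\otimes\mathbb M_{m_i}$.

Choose unital copies $\mathbb M_{m_i}\subset P_i$, and set
$$N_n=\Big(\bigoplus_i\mathbb M_{k_i}\otimes\mathbb M_{m_i}\Big)\oplus N(1-q). \tag{5.1}$$
This algebra contains $N$. The first summand is invariant because it contains the density $dg'q$. The second is invariant because $N$ is invariant and $q$ is fixed. Thus (b) and (c) hold.

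*The limit.* Let $\omega$ be the norm limit of the $\omega_n$. Then $\omega_n\le\omega\le4\omega_n$ for all $n\ge0$. For a faithful normal positive functional $\chi$, the identity $\sigma_t^\chi(x)=\mu^{it}x$ for all $t$ is equivalent to $\chi(xy)=\mu\chi(yx)$ for all $y$. By (a) and (b), $N_n$ is spanned by elements that satisfy this identity for every $\omega_j$ with $j\ge n$, with $\mu$ independent of $j$. The identity passes to $\omega$.

Hence $(N_n)$ is a tower of invariant subalgebras of $(M,\omega)$. Lemma 4.2 now gives (T1) and, together with (c), gives (T2). ∎

### Proof of Theorem C

It suffices to find a faithful normal state and a tower of invariant subalgebras with weak\*-dense union. The union is then dense in each $L^p$, by Kaplansky's theorem and the inequality
$$\|x\|_p\le\|x\|^{1-1/p}\|x\|_1^{1/p}. \tag{5.2}$$
Proposition 4.3 gives the conclusion.

In type $\mathrm I_\infty$, use Case 1. In type $\mathrm{III}_\lambda$ with $0<\lambda\le1$, the factor is an infinite tensor product of matrix algebras ([Co2], [H2]), so a product state works.

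In the remaining types, use the construction of Case 3, omitting requirement (c). Fix a $\|\cdot\|_2$-dense sequence in $M$. At stage $n$, choose $L$ and $q$ so large that $qLq$ approximates its first $n$ terms within $1/n$. The algebras $P_i$ are injective, hence hyperfinite [Co2]. In (5.1), replace the $\mathbb M_{m_i}$ by finite-dimensional unital subalgebras of $P_i$ so that $N_n$ approximates these terms within $2/n$. Properties (a) and (b) are unaffected.

The resulting tower is dense in $L^2(M,\omega)$. Its weak\* closure is invariant, and therefore equals $M$. Finally normalize $\omega$. ∎

## 6. Proof of Theorem B

The implication (3)⇒(2) is trivial. For (2)⇒(1), the partial sum operators are uniformly bounded on $A$, hence on $M$ by Kaplansky's theorem. They are self-adjoint, so (4.1) applies.

Assume (1), and fix a norm-dense subspace $D\subset A$. Let $\mathcal F$ be the algebra of operators on $M$ of the form $\sum_{i=1}^n\langle\cdot,b_i\rangle a_i$ with $a_i,b_i\in D$. It is closed under $\dagger$. It contains the orthogonal projection $P_E$ onto each finite-dimensional $E\subset D$.

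We shall exhaust $A$ by uniformly embedded copies of algebras from the tower. We then straighten the inclusions between successive copies, so that the Haar system can be transported block by block.

**Lemma 6.1.** *Every linear map $\theta$ from a finite-dimensional normed space into $M$ is a pointwise $\|\cdot\|_2$-limit of maps into $D$ of norm at most $\|\theta\|$.*

*Proof.* The algebra $M$ is a direct summand of $A^{**}$. So (F1) gives maps into $A$, with the required norm bound, that converge to $\theta$ pointwise weak\* in $M$, and hence weakly in $L^2$. Take convex combinations, perturb into $D$, and rescale. ∎

**Lemma 6.2.** *There is a constant $\Lambda$ such that, for every finite-dimensional $E\subset D$, some $T\in\mathcal F$ satisfies $T=T^\dagger$, $T|_E=\mathrm{id}$ and $|T|\le\Lambda$.*

*Proof.* Let $c=\sup_n|T_n|$. Since $T_n$ is bounded for $\|\cdot\|_1$, it has the form $\sum\langle\cdot,b_i\rangle a_i$ with $a_i\in A$ and $b_i\in M$. By Kaplansky's theorem, this formula extends $T_n$ to $M$ with the same bounds.

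By Lemma 6.1, choose a contraction $\kappa:\operatorname{span}\{b_i\}\to D$ with each $\|\kappa b_i-b_i\|_2$ small. The operator $\sum\langle\cdot,\kappa b_i\rangle a_i$ is close to $T_n$ in operator norm. Its adjoint is $\kappa T_n^\dagger$, which has norm at most $c$.

Take $n$ large and perturb the $a_i$ into $D$. We obtain $R_0\in\mathcal F$ with $|R_0|\le c+1$ and $|(1-R_0)P_E|\le1$. Then $R=R_0+(1-R_0)P_E$ fixes $E$ pointwise. Take $T=1-(1-R)^\dagger(1-R)$. ∎

Let $(N_k)$ be the tower from Proposition 5.1. The next lemma says that the embeddings in (T1) and (T2) can be made orthogonal to prescribed finite-dimensional spaces.

**Lemma 6.3.** *There is a constant $K$ with the following properties.*

* (i) *For every $l$ and every finite-dimensional $E\subset D$, the algebra $N_l$ has a $K$-embedding in $D\cap E^\perp$.*
* (ii) *For every $k$, every finite-dimensional $F\subset M$ has a $K$-embedding in $N_l\ominus N_k$ for some $l>k$.*

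*Proof.* Let $K_0$ be the constant in Proposition 5.1. The algebra $M$ contains a unital diffuse abelian von Neumann subalgebra, and hence a unitary $u$ with $u^n\to0$ weak\*.

Let $\theta$ be a $c$-embedding of a finite-dimensional space in $M$. Then $u^n\theta$ is also a $c$-embedding, and $P_Eu^n\theta\to0$. Approximate $u^n\theta$ by Lemma 6.1, apply $1-P_E$, and use Lemma 4.1. This produces a $(c+1)$-embedding in $D\cap E^\perp$. Together with (T1), it proves (i).

For (ii), the same argument gives, for any $s$, a family of $s$ two-embeddings of $F$ in $M$ with mutually orthogonal ranges. Apply (T2) to the sum of these ranges. We obtain $2K_0$-embeddings $\theta_1,\dots,\theta_s:F\to N_l$ with orthogonal ranges, where we may take $l>k$.

Let $\mathcal E_k$ be the expectation onto $N_k$. The Hilbert–Schmidt norms satisfy
$$\sum_{j=1}^s\|\mathcal E_k\theta_j\|_{HS}^2\le\dim N_k .$$
Since $F$ and $N_k$ are fixed, some $|\mathcal E_k\theta_j|$ is arbitrarily small when $s$ is large. Apply Lemma 4.1 to the maps $(1-\mathcal E_k)\theta_j$. ∎

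The key step turns an approximation of the identity into an embedded copy of a whole algebra $N_l$.

**Lemma 6.4.** *Put $C=Ke^{\pi K^2\Lambda}$. Given $k$ and a finite-dimensional $E\subset D$, there exist $l>k$, a $K\Lambda$-embedding $V:E\to N_l\ominus N_k$, and a $C$-embedding $J:N_l\to D$ such that $JVx=x$ for all $x\in E$.*

*Proof.* Take $T$ from Lemma 6.2, and put $F=T(M)$, so that $E\subset F\subset D$. By Lemma 6.3, choose $K$-embeddings
$$\theta:F\to N_l\ominus N_k,\qquad I:N_l\to D\cap F^\perp .$$
The map $V=\theta T:M\to N_l$ satisfies $|V|\le K\Lambda$. Its adjoint is $T\theta^\dagger$, where $\theta^\dagger:N_l\to F$ is the Hilbert space adjoint. Thus $V^\dagger V=T^2$ is the identity on $E$, and $V|_E$ is a $K\Lambda$-embedding.

Put $W=IV\in\mathcal F$. The range of $I$ is orthogonal to $F$, so $TI=0$ and $I^\dagger|_E=0$. Therefore
$$W^2=0,\qquad W^\dagger x=0,\qquad W^\dagger Wx=x\qquad(x\in E).$$
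The skew-adjoint operator $\Delta=W^\dagger-W$ then satisfies $\Delta(Wx)=x$ and $\Delta x=-Wx$ for $x\in E$. Hence
$$e^{t\Delta}Wx=(\cos t)\,Wx+(\sin t)\,x\qquad(x\in E).$$

The operator $U=e^{\pi\Delta/2}$ belongs to $1+\mathcal F$ and preserves inner products. Its power series gives
$$|U|\le e^{\pi|W|}\le e^{\pi K^2\Lambda}.$$
So $J=UI$ is a $C$-embedding with values in $D$, and $JVx=UWx=x$ on $E$. ∎

### Construction of the basis

Let $(x_n)\subset D$ be norm-dense in $A$. Put $k_0=0$, and take a $C$-embedding $J_0:N_0\to D$.

Suppose that a $C$-embedding $J_n:N_{k_n}\to D$ has been chosen. Apply Lemma 6.4 with $k=k_n$ and $E=J_n(N_{k_n})+\mathbb Cx_{n+1}$. Put $k_{n+1}=l$ and $J_{n+1}=J$.

We now have two maps $N_{k_n}\to N_{k_{n+1}}$: the inclusion $i$, and $j=VJ_n$. Both preserve inner products, their ranges are orthogonal, and $|j|\le K\Lambda C$. In particular $(i-j)^\dagger(i-j)=2$. It follows that
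$$S=1-(i-j)(i-j)^\dagger$$
is a self-adjoint unitary on the Hilbert space $N_{k_{n+1}}$, and that $Si=j$.

Therefore $G_n=J_{n+1}S$ is a $C_1$-embedding, where $C_1=C\big(1+(1+K\Lambda C)^2\big)$ does not depend on $n$. It satisfies
$$G_n|_{N_{k_n}}=J_{n+1}VJ_n=J_n,\qquad G_n(N_{k_{n+1}})=J_{n+1}(N_{k_{n+1}}). \tag{6.1}$$

Let $(\eta_m)$ be the Haar system of the tower. Define $f_1=J_0\eta_1$ and
$$f_m=G_n\eta_m\qquad\text{for }\dim N_{k_n}<m\le\dim N_{k_{n+1}} .$$
By (6.1) and induction, $(f_m)\subset D$ is orthonormal, and for $m$ in this range
$$\operatorname{span}\{f_1,\dots,f_m\}=G_n\big(\operatorname{span}\{\eta_1,\dots,\eta_m\}\big).$$
The $m$-th partial sum operator is thus
$$\sum_{r\le m}\langle\cdot,f_r\rangle f_r=G_nH_mG_n^\dagger .$$
By (4.1) and Proposition 4.3, $|G_nH_mG_n^\dagger|\le2C_1^2$. So the partial sum operators have norm at most $2C_1^2$ on $A$ and on every $L^p(M,\varphi)$.

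The span of $(f_m)$ contains every $x_n$, so it is dense in $A$. By Kaplansky's theorem and (5.2), it is dense in $L^p$ for $p<\infty$. This proves (3).

Finally, suppose that $\varphi$ is a trace. A separable symmetric space $\mathfrak E$ is fully symmetric, so every operator $T$ bounded on both $M$ and $L^1$ has norm at most $|T|$ on $\mathfrak E(M,\varphi)$ [DDP]. Separability also implies that $M$ is dense in $\mathfrak E(M,\varphi)$, and that bounded $\|\cdot\|_2$-convergent sequences in $M$ converge in $\mathfrak E(M,\varphi)$. Hence $A$ is dense in $\mathfrak E(M,\varphi)$, and $(f_m)$ is a basis of this space too. ∎

### Proof of the Corollary

Since $\Gamma$ is nonamenable, $L\Gamma$ has no injective direct summand, so it is of type $\mathrm{II}_1$. Since $\Gamma$ is hyperlinear, $L\Gamma$ is QWEP by (F3).

Weak amenability gives finitely supported functions $m_n\to1$ pointwise whose Fourier multipliers $T_n$ are uniformly bounded on $L\Gamma$. Thus $T_nx\to x$ in norm on $C_r^*(\Gamma)$. The adjoint $T_n^\dagger$ has symbol $\overline{m_n}$. It has the same norm as $T_n$, because complex conjugation of Fourier coefficients is isometric. So $\sup_n|T_n|<\infty$ by (4.1). Apply Theorem B with $A=C_r^*(\Gamma)$ and $D=\mathbb C[\Gamma]$. ∎

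**Further examples.** Let $N$ be any infinite-dimensional hyperfinite factor with separable predual, with the state and tower from the proof of Theorem C. Theorem B applies to $M=L\mathbb F_2\mathbin{\bar\otimes}N$, with the product state and $A=C_r^*(\mathbb F_2)\otimes\overline{\bigcup_k N_k}$. To verify (1), tensor the uniformly completely bounded multipliers on $\mathbb F_2$ with the expectations onto $N_k$. This gives non-hyperfinite examples of each of the types $\mathrm{II}_1$, $\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$, $0\le\lambda\le1$.

## References

* [BF] M. Bożejko, G. Fendler, *A note on certain partial sum operators*, Banach Center Publ. 73 (2006).
* [CPS] M. Caspers, D. Potapov, F. Sukochev, *The Walsh basis in the $L^p$-spaces of hyperfinite $\mathrm{III}_\lambda$ factors, $0<\lambda\le1$*, arXiv:1111.2403.
* [Co1] A. Connes, *Une classification des facteurs de type III*, Ann. Sci. École Norm. Sup. 6 (1973).
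* [Co2] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).
* [CS] A. Connes, E. Størmer, *Homogeneity of the state space of factors of type $\mathrm{III}_1$*, J. Funct. Anal. 28 (1978).
* [CT] A. Connes, M. Takesaki, *The flow of weights on factors of type III*, Tôhoku Math. J. 29 (1977).
* [DDP] P. G. Dodds, T. K. Dodds, B. de Pagter, *Fully symmetric operator spaces*, Integral Equations Operator Theory 15 (1992).
* [G+] A. González-Pérez, B. Lyu, J. Parcet, J. Pérez-García, S. Wang, T. Zhao, *Radial multipliers on mixed-norm spaces over free groups*, arXiv:2611.40307.
* [H1] U. Haagerup, *An example of a non nuclear C\*-algebra which has the metric approximation property*, Invent. Math. 50 (1979).
* [H2] U. Haagerup, *Connes' bicentralizer problem and uniqueness of the injective factor of type $\mathrm{III}_1$*, Acta Math. 158 (1987).
* [Jo] W. B. Johnson, *Finite-dimensional Schauder decompositions in $\pi_\lambda$ and dual $\pi_\lambda$ spaces*, Illinois J. Math. 14 (1970).
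* [JRZ] W. B. Johnson, H. P. Rosenthal, M. Zippin, *On bases, finite dimensional decompositions and weaker structures in Banach spaces*, Israel J. Math. 9 (1971).
* [JNRX] M. Junge, N. J. Nielsen, Z.-J. Ruan, Q. Xu, *$\mathcal{COL}_p$ spaces—the local structure of non-commutative $L_p$ spaces*, Adv. Math. 187 (2004).
* [JR] M. Junge, Z.-J. Ruan, *Approximation properties for noncommutative $L_p$-spaces associated with discrete groups*, Duke Math. J. 117 (2003).
* [Ki] E. Kirchberg, *On non-semisplit extensions, tensor products and exactness of group C\*-algebras*, Invent. Math. 112 (1993).
* [Ko] H. Kosaki, *Applications of the complex interpolation method to a von Neumann algebra: non-commutative $L^p$-spaces*, J. Funct. Anal. 56 (1984).
* [Lu] W. Lusky, *A note on Banach spaces containing $c_0$ or $C_\infty$*, J. Funct. Anal. 62 (1985).
* [MV] T. Mei, S. Vargas-Loaiza, *Fourier rearrangements on discrete groups: $L^p$ and operator-norm subsequence convergence*, arXiv:2609.15823.
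* [Oz1] N. Ozawa, *About the QWEP conjecture*, Internat. J. Math. 15 (2004).
* [Oz2] N. Ozawa, *Weak amenability of hyperbolic groups*, Groups Geom. Dyn. 2 (2008).
* [Pe] A. Pełczyński, *Any separable Banach space with the bounded approximation property is a complemented subspace of a Banach space with a basis*, Studia Math. 40 (1971).
* [Pi] G. Pisier, *Seemingly injective von Neumann algebras*, arXiv:2010.13743.
* [PS] D. Potapov, F. Sukochev, *The Haar system in the preduals of hyperfinite factors*, arXiv:0808.2851.
* [Sz] S. J. Szarek, *A Banach space without a basis which has the bounded approximation property*, Acta Math. 159 (1987).
* [Ta] M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.
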